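# The Weil–Petersson metric is conical at finite distance

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe the Weil–Petersson metric near a Calabi–Yau variety with arbitrary canonical singularities, over a base of any dimension. The squared distance to the singular fiber is asymptotic to Calabi's diastasis, an explicit function of the periods, with a sharp error term. The volume density exists and is a positive rational number.

We then prove that the rescaled metrics converge to a Kähler cone on a quasi-projective variety, smoothly on compact subsets of the cone and without loss of volume. For moduli spaces of threefolds the cone is special Kähler. Thus the conical rigid limit expected in physics exists at every such point.

## 0. Introduction

### 0.1. Motivations

The Weil–Petersson metric on a moduli space of polarized Calabi–Yau manifolds is in general incomplete. Wang [W1] showed that a one-parameter degeneration is at finite distance exactly when $NF^n_\infty=0$, and conjectured the same criterion over any base. Lee [L] proved this outside codimension two, and Monnee [M] recently proved it in general. By work of Wang, Tosatti, Takayama and Zhang [W2, To, Ta, Z], a one-parameter degeneration at finite distance can be filled in, after base change, by a Calabi–Yau variety with canonical singularities.

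These results say which points are added in the metric completion. They do not say what the metric looks like there. At infinite distance, the nilpotent orbit gives a first approximation of the potential. At finite distance this approximation is constant, and the whole metric comes from the neglected terms. In one parameter these can be expanded by hand. In several parameters the discriminant can be very singular, and many terms with different logarithmic factors compete.

Two sources suggest an answer. For the complex hyperbolic metrics on moduli of weighted points on $\mathbb P^1$, de Borbon and Spotti [dBS] describe the tangent cones and compute their densities; see also [Sp]. In physics, a finite distance singularity of a threefold is expected to have a scale invariant *rigid limit*, the Seiberg–Witten geometry of a superconformal theory [GVW, SV, XY]. Rigid limits have been computed in many examples, for instance in [B, CMP]. I know of no general existence theorem. The purpose of this paper is to prove one.

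### 0.2. Statements of the main results

A *Calabi–Yau variety* is a connected normal projective $n$-fold with canonical singularities and trivial dualizing sheaf. Let $(S,s)$ be a normal germ of dimension $m\ge1$. Let $f:\mathfrak X\to S$ be a flat projective family of Calabi–Yau varieties, smooth over a dense Zariski open set $S^\circ\subset S_{\rm reg}\setminus\{s\}$.

We assume that $f$ is *effective*: its Kodaira–Spencer classes do not vanish identically along any nonconstant disc in $S$. This holds when $S$ is finite over the moduli space. No assumption is made on the discriminant, and $X_s$ may be obstructed.

For $t\in S^\circ$, let $d(t)$ be the infimum of the lengths, in the Weil–Petersson metric $g$, of paths in $S^\circ$ that start at $t$ and tend to $s$. Put $B(\rho)=\{d<\rho\}$. The holomorphic volume form of $X_s$ specializes to a monodromy invariant class $v\in H^n(X_t,\mathbb C)$. If $\Omega_t$ is a holomorphic volume form on $X_t$, set

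$$
D(t)=\log\frac{\left|\int\Omega_t\wedge\bar v\right|^2}{\left|\int\Omega_t\wedge\bar\Omega_t\right|\,\left|\int v\wedge\bar v\right|}.
$$

When $X_s$ is smooth, this is Calabi's diastasis (cf. [BBDR]).

**Theorem 0.1** (= Proposition 2.2 + Theorem 2.4). *Near $s$ the function $D$ is positive on $S^\circ$ and tends to zero at $s$. Uniformly as $t\to s$,*

$$
d(t)^2=D(t)\left(1+O\big(|\log D(t)|^{-2}\big)\right).
$$

*To the same accuracy, $d(t)$ is the length of a radius of a holomorphic disc centered at $s$.*

The error term is sharp for a node (Example 4.5).

**Theorem 0.2** (= Theorem 3.1). *The density*

$$
\Theta(s)=\lim_{\rho\to0}\frac{\operatorname{Vol}B(\rho)}{\pi^m\rho^{2m}/m!}
$$

*exists and is a positive rational number. Its denominator divides the order of $GL_{b_n}(\mathbb F_3)$, where $b_n=\dim H^n(X_t)$.*

This is an analogue of Thie's theorem [Th] that the density of a complex analytic set is a positive integer. In particular $\Theta(s)$ has a positive lower bound depending only on $b_n$.

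**Theorem 0.3** (= Theorem 4.4). *There is a smooth quasi-projective variety $\mathcal C$ of pure dimension $m$ with a Kähler cone metric $g_{\mathcal C}=dr^2+r^2g_{\rm link}$. It has an algebraic $\mathbb C^*$-action such that, on each component, $r(\lambda x)=|\lambda|^a r(x)$ for some integer $a>0$. There are open sets $U_\rho\subset\mathcal C$, eventually containing any compact set as $\rho\to0$, and smooth embeddings $\psi_\rho:U_\rho\to S^\circ$, with the following properties.*

1. *As $\rho\to0$, the metrics $\rho^{-2}\psi_\rho^*g$ and the pulled back complex structures converge in $C^\infty_{\rm loc}$ to those of $\mathcal C$. Moreover $\rho^{-1}d\circ\psi_\rho\to r$ locally uniformly.*
2. *For all $R,\varepsilon>0$ there is a compact $U\subset\mathcal C$ such that $\operatorname{Vol}\big(B(R\rho)\setminus\psi_\rho(U)\big)\le\varepsilon\rho^{2m}$ for small $\rho$. In particular $\mathcal C$ has density $\Theta(s)$.*
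3. *If $n=3$ and $m=h^{2,1}_{\rm prim}(X_t)$, then $\mathcal C$ is a conical affine special Kähler manifold.*

The metrics converge without passing to a subsequence. The link may be noncompact or disconnected, just as for the smooth part of the tangent cone of an analytic set. We do not prove Gromov–Hausdorff convergence; see Remark 4.7.

The idea of the proof is as follows. Normalize $\Omega_t$ so that $\eta=\Omega_t-v$ is orthogonal to $v$. We show that $\eta$ is almost tangent to the period image, uniformly in the degenerating Hodge norm. This is a Hodge-theoretic form of Whitney's condition (b) [Wh], and it gives Theorem 0.1. It also makes $\log D$ almost plurisubharmonic, so the density becomes a Lelong number. For Theorem 0.3 we construct a resolution on which the relevant Hodge norms are sums of monomials with logarithmic coefficients. The volume then concentrates on finitely many torus bundles over boundary strata, and these form the cone.

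**Remark 0.4.** The family is used only in Proposition 2.2. All three theorems hold for an abstract variation of Hodge structure at an isolated finite point (Definition 2.1).

## 1. Preliminaries

We write $A\lesssim B$ for $A\le CB$, and $A\asymp B$ if also $B\lesssim A$. We abbreviate plurisubharmonic to psh.

### 1.1. The Weil–Petersson metric

Let $\mathbb V$ be a polarized integral variation of Hodge structure with fiber $V$, of types $(n-q,q)$ for $0\le q\le n$, and with $h^{n,0}=1$. Let $h$ be the flat Hermitian form given by the polarization, with $(-1)^qh$ positive on $H^{n-q,q}$. Changing these signs gives the Hodge norm $\|\cdot\|$, so $|h(b,b')|\le\|b\|\|b'\|$.

For a local holomorphic generator $\Omega$ of $\mathcal F^n$ and a $(1,0)$-vector $\xi$, the Weil–Petersson form and norm are [Ti]

$$
\omega=-\tfrac{\sqrt{-1}}2\,\partial\bar\partial\log\|\Omega\|^2,\qquad
|\xi|=\frac{\|(\nabla_\xi\Omega)^{n-1,1}\|}{\|\Omega\|}. \tag{1.1}
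$$

The real vector $\xi+\bar\xi$ has length $|\xi|$, and the volume form is $\omega^m/m!$. We allow $\omega$ to be semipositive.

By Griffiths' curvature formula [G], the curvature of $\mathcal F^{n-1}/\mathcal F^n$ in the direction $\xi$ is at least $-|\xi|^2$. Hence, for every holomorphic section $\alpha$ of the dual bundle,

$$
\log\big(\|\alpha\|/\|\Omega\|\big)\ \text{ is psh.} \tag{1.2}
$$

### 1.2. The norm estimates

Suppose $\mathbb V$ is defined on $Y\setminus E$, where $E=\bigcup E_j$ has simple normal crossings and the local monodromies are unipotent. A *chart* is a small coordinate polydisc in which $E=\{t_1\cdots t_k=0\}$. We shrink charts freely. Put $y_j=-\log|t_j|$.

Let $\mathcal V$ be the Deligne extension. The $\mathcal F^p$ extend to subbundles of $\mathcal V$ [Sch]. In a chart, holomorphic sections of $\mathcal V$ have the form $\sigma=t^Nb(t)$. Here $b$ is holomorphic with values in $V$, $t^N=\exp(\sum N_j\log t_j)$, and $N_j$ is the appropriate multiple of the $j$-th monodromy logarithm. Thus

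$$
\nabla\sigma=t^N\Big(db+\sum_j N_jb\,d\log t_j\Big).
$$

We write $\partial_j\sigma$ for $t^N\partial b/\partial t_j$.

Order the components of $E$ in the chart. Let $W^p$ be the weight filtration of $N_1+\dots+N_p$, centered at zero. Put $\tau_p=y_p/y_{p+1}$, with $y_{k+1}=1$.

**Theorem 1.1** ([CKS, Theorem 5.21], [Kas, §3.4]). *There is a splitting $V=\bigoplus_{\ell\in\mathbb Z^k}V_\ell$ with $W^p_l=\bigoplus_{\ell_p\le l}V_\ell$. For each $\epsilon>0$, on the sector where all $\tau_p\ge\epsilon$,*

$$
\|t^Nb\|^2\asymp\sum_\ell\tau^\ell|b_\ell|^2,\qquad \tau^\ell=\prod_p\tau_p^{\ell_p}.
$$

The hypothesis $h^{n,0}=1$ is not needed here. Uniformity in $t_{k+1},\dots,t_m$ follows by treating them as boundary coordinates with $N_j=0$. We use three further facts.

- The operator $N_j$ preserves every $W^p$ and lowers it by two when $p\ge j$. Hence $\|N_j\|\lesssim 1/y_j$.
- A psh function off $E$ that is at most $C\log(2+\sum y_j)$ is locally bounded above, and so extends across $E$. To see this, subtract $\epsilon\sum y_j$, apply the maximum principle, and let $\epsilon\to0$.
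- On a disc, a generator $\Omega$ of $\mathcal F^n$ satisfies $\|\Omega\|^2\asymp y^l$, where $l$ is maximal with $N^l\Omega(0)\ne0$ [W1].

### 1.3. Three lemmas

We work in a chart, with a generator $\Omega$ of $\mathcal F^n$.

**Lemma 1.2.** *Let $J\subset\{1,\dots,k\}$. If $\sigma$ is holomorphic and $N_j\sigma=0$ on $E_j$ for all $j\notin J$, then*

$$
\|\sigma\|^2\lesssim\Big(1+\sum_{j\in J}y_j\Big)^n.
$$

*Proof.* We may assume $y_1\ge\dots\ge y_k$. Let $q$ be the first index in $J$, or $k+1$ if $J$ is empty. Write $\sigma=t^Nb$, and let $b^{(j)}$ be $b$ with $t_1,\dots,t_j$ set to zero.

For $j<q$, the vector $b^{(j)}$ is killed by $N_1,\dots,N_j$, so it lies in $W_0^1\cap\dots\cap W^j_0$. The difference $b^{(j-1)}-b^{(j)}$ is $O(|t_j|)$ and lies in $W^1_0\cap\dots\cap W_0^{j-1}$. By Theorem 1.1, it contributes $O(|t_j|y_j^{n/2})=O(1)$ to $\|\sigma\|$. The remaining term $b^{(q-1)}$ contributes $O(y_q^{n/2})$. ∎

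**Lemma 1.3.** *If $u$ is a holomorphic section of $\mathcal F^{n-1}$ with $u(0)\notin\mathcal F^n$, then $\|u\|\|\Omega\|\gtrsim1$ near $0$.*

*Proof.* Choose a holomorphic functional $\alpha$ on $\mathcal F^{n-1}/\mathcal F^n$ with $\alpha(u)=1$. The function in (1.2) has logarithmic growth in $\sum y_j$, so it is bounded above. Thus $1\le\|\alpha\|\|u\|\lesssim\|\Omega\|\|u\|$. ∎

**Lemma 1.4.** *If $N_j\Omega(0)=0$ for all $j$, then $N_j\Omega=0$ on $E_j$ for all $j$.*

*Proof.* The function $\phi=-\log\|\Omega\|^2$ extends to a psh function. On a disc meeting $E$ only at its center, the value of $\phi$ at the center is its upper limit along the disc. Apply the one-variable estimate to the diagonal disc to get $\phi(0)>-\infty$.

If $N_j\Omega\not\equiv0$ on $E_j$, transversal discs give $\phi=-\infty$ on a dense open subset of $E_j$. Then $\phi\equiv-\infty$ on $E_j$, a contradiction. ∎

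## 2. A Distance Formula at Finite Points

### 2.1. Isolated finite points

Let $\mathbb V$ be defined on $S^\circ$. Let $G$ be its monodromy group modulo $3$, and $S'\to S$ the corresponding normal Galois cover. Choose a $G$-equivariant projective resolution $Y\to S'$, isomorphic over $S^\circ$, on which the preimage $E$ of $S\setminus S^\circ$ has simple normal crossings. All spaces are germs along the preimage of $s$.

The local monodromies on $Y$ are quasi-unipotent and congruent to $1$ modulo $3$, hence unipotent. A single-valued flat section is killed by every $N_j$, so it extends to a holomorphic section of $\mathcal V$.

**Definition 2.1.** The point $s$ is an *isolated finite point* if there is a nonzero flat section $v$ of $\mathbb V_{\mathbb C}$ on $S^\circ$ such that $\{z\in Y:v\in\mathcal F^n_z\}$ is exactly the fiber over $s$.

The Deligne extension commutes with pullback, so this does not depend on $Y$.

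**Proposition 2.2.** *For a family as in Section 0.2, the point $s$ is an isolated finite point for the primitive middle cohomology.*

*Proof.* By Grauert's theorem, $R^nf_*\mathcal O$ is a line bundle and commutes with base change. We may assume that $\mathfrak X$ retracts to $X_s$. This gives the specialization map ${\rm sp}:H^n(X_s)\to H^n(X_t)$.

Let $\tilde X_s\to X_s$ be a resolution. Since $X_s$ has rational singularities, the map

$$
H^n(X_s,\mathbb C)\to H^n(X_s,\mathcal O)=H^n(\tilde X_s,\mathcal O)
$$

is onto [Ko, Theorem 12.3]. The image of $H^n(X_s)$ in $H^n(\tilde X_s)$ is a Hodge substructure, so it contains $H^{n,0}$. By strictness, some $\alpha_0\in F^nH^n(X_s)$ maps to a generator of $H^{n,0}$.

Put $v={\rm sp}(\alpha_0)$. The class $\bar\alpha_0$ generates $R^nf_*\mathcal O$ near $s$, so $v\ne0$. For $z\in Y$ over $s$, choose a disc meeting $E$ only at $z$. Specialization to the limit along this disc is a morphism of mixed Hodge structures [St]. Hence $v\in\mathcal F^n_z$, and in particular $v$ is primitive.

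Suppose the image of $\{v\in\mathcal F^n\}$ in $S$ has positive dimension at $s$. Choose a small disc $\Delta$ in this image, close to $s$, over which $R^nf_*\mathbb Q$ is constant and the family has a simultaneous resolution. Fix $o\in\Delta$. For $t\in S$ near $o$, specialization from $X_o$ gives a nonzero map

$$
c_t:H^n(X_o,\mathbb C)\to H^n(X_t,\mathcal O),
$$

depending holomorphically on $t$. For $t\in S^\circ$, its kernel is that of $\alpha\mapsto\int\Omega_t\wedge{\rm sp}(\alpha)$.

Now pass to a point of $Y$ over $t\in\Delta$ at which $\mathcal F^n=\mathbb Cv$. The last functional tends to a nonzero multiple of $\alpha\mapsto\int v\wedge{\rm sp}(\alpha)$. This is independent of $t$. It is nonzero because $\bar v$ is a specialized class and $h(v,v)>0$, by the one-variable estimate with $l=0$. Thus $\ker c_t$ is constant on $\Delta$ near $o$.

The image of $H^n(X_t)$ in $H^n(\tilde X_t)$ is therefore a subvariation containing $H^{0,n}$ whose $F^1$ is flat. A complementary subvariation lies in $F^1$, so $F^1H^n(\tilde X_t)$ is flat. Consequently the Kodaira–Spencer class of $\tilde X_t$ induces the zero map $H^{n-1}(\tilde X_t,\Omega^1)\to H^n(\tilde X_t,\mathcal O)$.

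We finish with an argument going back to Kawamata [Kaw]. By pullback of Kähler differentials, the Kodaira–Spencer class in $\operatorname{Ext}^1(\Omega^1_{X_t},\mathcal O)$ induces the zero map $H^{n-1}(X_t,\Omega^1)\to H^n(X_t,\mathcal O)$. By Serre duality, that class is zero. This contradicts effectivity. ∎

### 2.2. An approximate Euler equation

From now on, $s$ is an isolated finite point. As just noted, $h(v,v)>0$, and we normalize $h(v,v)=1$. Near the fiber over $s$ there is a unique generator $\Omega$ of $\mathcal F^n$ with $h(\Omega,v)=1$. Put

$$
\eta=\Omega-v,\qquad K=-h(\eta,\eta).
$$

Then $h(\eta,v)=0$, and

$$
\|\Omega\|^2=1-K,\qquad D=-\log(1-K),\qquad \omega=\tfrac{\sqrt{-1}}2\,\partial\bar\partial D.
$$

The form $h$ is indefinite on $v^\perp$ in general, so even the positivity of $D$ requires proof.

The section $\eta$ of $\mathcal V$ vanishes exactly on the fiber over $s$. After blowing up, its coefficients generate the ideal of a divisor

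$$
Z=\sum a_jE_j
$$

supported on that fiber. In a chart centered at a point of $Z$, write $\eta=t^aw$ with $w(0)\neq0$. Put $L=\sum a_jy_j$.

**Proposition 2.3.** *The following hold in a small such chart.*

**(a)** *The function $D$ extends to a continuous psh function, and*

$$
D=(1+O(L^{-2}))\|\eta\|^2,\qquad |t^a|^2\lesssim D\lesssim|t^a|^2L^n.
$$

**(b)** *For every $(1,0)$-vector $\xi$,*

$$
|\xi|=(1+O(D))\|\nabla_\xi\eta\|,\qquad |\xi D|\le(1+CL^{-2})\sqrt D\,|\xi|.
$$

**(c)** *Suppose $a_i>0$ and $y_i\ge\frac12\max_{a_j>0}y_j$. Then $\xi_i=a_i^{-1}t_i\partial/\partial t_i$ satisfies*

$$
\|\nabla_{\xi_i}\eta-\eta\|\lesssim\|\eta\|/L,\qquad
\operatorname{Re}\xi_iD\ge(1-CL^{-2})\sqrt D\,|\xi_i|.
$$

*Proof.* By Lemma 1.4, $N_j\eta=0$ on $E_j$ for all $j$. If $a_j=0$ and $a_i>0$, it follows that $N_j$ kills both $w$ and $\partial_iw$ on $E_j$. Lemma 1.2 gives

$$
\|w\|+\|\partial_iw\|\lesssim L^{n/2}. \tag{2.1}
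$$

This bound does not involve the $y_j$ with $a_j=0$, which may be arbitrarily large compared with $L$. In particular $\|\eta\|\lesssim e^{-L}L^{n/2}$ and $\|\Omega\|\asymp1$.

By Griffiths transversality,

$$
u_i=t^{-a}\nabla_{t_i\partial_i}\eta=a_iw+N_iw+t_i\partial_iw
$$

is a holomorphic section of $\mathcal F^{n-1}$ with $h(u_i,v)=0$. Since $N_i$ is nilpotent, $u_i(0)\ne0$. Hence $u_i(0)\notin\mathcal F^n_0=\mathbb Cv$, and Lemma 1.3 gives $\|u_i\|\gtrsim1$.

For $i$ as in (c) we have $y_i\asymp L$. Thus (2.1) and $\|N_i\|\lesssim1/y_i$ give

$$
\|u_i-a_iw\|\lesssim\|w\|/L+e^{-cL}
$$

for some $c>0$. Such an $i$ exists at every point. It follows first that $\|w\|\gtrsim1$ for large $L$, and then that the first estimate in (c) holds.

Write $\eta_\xi=\nabla_\xi\eta\in\mathcal F^{n-1}$. Since $h(\eta_\xi,\Omega)=h(\eta_\xi,\eta)$, the $(n,0)$-part of $\eta_\xi$ has norm $O(\|\eta\|\|\eta_\xi\|)$. By (1.1), the three quantities

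$$
|\xi|^2,\qquad \|\eta_\xi\|^2,\qquad -h(\eta_\xi,\eta_\xi) \tag{2.2}
$$

agree up to factors $1+O(\|\eta\|^2)$. Taking $\xi=\xi_i$, we also see that $\eta$ is within $O(\|\eta\|/L)$ of $H^{n-1,1}$. The Hodge decomposition is orthogonal, so

$$
K=(1+O(L^{-2}))\|\eta\|^2.
$$

This proves the estimates in (a). Part (b) follows from (2.2) and $\xi K=-h(\eta_\xi,\eta)$. For $\xi=\xi_i$ we have

$$
\begin{aligned}
2\operatorname{Re}\xi K&=-h(\eta_\xi,\eta_\xi)+K+h(\eta_\xi-\eta,\eta_\xi-\eta)\\
&\ge(1-CL^{-2})(|\xi|^2+K)\ge2(1-CL^{-2})|\xi|\sqrt K.
\end{aligned}
$$

This completes (c).

Finally, write $\eta=t^Nb$. Since $N_jb$ is divisible by $t_j$, every term of $t^Nb$ containing $\log t_j$ has a factor $t_j$. Hence $K$ and $D$ extend continuously. The extension of $D$ is psh because $D$ is psh off $E$. ∎

### 2.3. The distance

**Theorem 2.4.** *At an isolated finite point, $d=\sqrt D\,(1+O(|\log D|^{-2}))$. The same formula holds for the length of a suitable radius of a holomorphic disc joining the given point to $s$.*

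*Proof.* Paths in $S^\circ$ lift to $Y\setminus E$ with the same length. Finitely many charts cover $Z$, and $L\asymp|\log D|$ in each of them.

Fix a point $x$ near $Z$, and put $\epsilon=C|\log D(x)|^{-2}$ with $C$ large. By Proposition 2.3(b), the function $\sqrt D$ changes at rate at most $1+\epsilon$ per unit length on $\{D\le D(x)\}$. Along any path from $x$ to $Z$ it must go from $\sqrt{D(x)}$ to $0$ inside this set. This proves the lower bound.

For the upper bound, choose $i$ with $y_i(x)$ maximal among the indices with $a_i>0$. Move $t_i$ radially to zero, keeping the other coordinates fixed. Proposition 2.3(c) applies along the whole path. So $\sqrt D$ decreases at rate at least $1-\epsilon$ per unit length, and the length is at most $\sqrt{D(x)}/(1-\epsilon)$. ∎

**Corollary 2.5.** *Every nonzero holomorphic germ $u$ vanishing at $s$ has a positive rational scaling dimension:*

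$$
\lim_{\rho\to0}\frac{\log\sup_{B(\rho)}|u|}{\log\rho}=\min_{a_i>0}\frac{\operatorname{ord}_{E_i}u}{a_i}.
$$

*Proof.* Call the minimum $\delta$. Then $|u|\lesssim|t^a|^\delta$ in every chart. The two sides are comparable on a general disc transversal to a minimizing $E_i$. Finally, $\log d/\log|t^a|\to1$ by Theorem 2.4 and Proposition 2.3(a). ∎

## 3. The Volume Density

**Theorem 3.1.** *At an isolated finite point, the density exists and*

$$
\Theta(s)=\frac{Z\cdot(-Z)^{m-1}}{|G|}>0.
$$

The intersection number is an integer, since $Z$ is compact. The first two steps below follow Demailly's treatment of generalized Lelong numbers [De, Chapter III].

*Proof.* Put $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$, so that $\omega=\pi\,dd^cD$. We use Bedford–Taylor products [BT] of closed positive currents with locally bounded potentials. They put no mass on $E$. By Stokes' theorem, their mass on a relatively compact open set is unchanged when the potentials are modified on a compact subset of it.

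*Step 1: existence.* Put $u=\log D$. Proposition 2.3(b) gives

$$
dd^cu=D^{-1}dd^cD-du\wedge d^cu\ge-Cu^{-2}\,du\wedge d^cu.
$$

Therefore $p=u-A\log(-u)$ is psh near $Z$ for a large constant $A$. We take $A>n$. For $c\ll0$, define

$$
\nu(c)=\int_{\{p<c\}}\big(dd^c\max(p,c')\big)^m,\qquad c'<c.
$$

This is independent of $c'$ and nondecreasing in $c$. Let $\nu=\lim_{c\to-\infty}\nu(c)$.

We have $D=\gamma(p)$, where $\gamma$ is convex and increasing near $-\infty$, with $\gamma'(p)=D/(1+A/|u|)$. We claim that

$$
\nu\le\gamma'(c)^{-m}\int_{\{p<c\}}(dd^cD)^m\le\nu(c+1). \tag{3.1}
$$

For the upper bound, replace $\gamma$ to the right of $c$ by its tangent line, and apply Stokes' theorem on $\{p<c+1\}$. For the lower bound, take $c_1<c$. Replace $\gamma$ to the left of $c_1$ by its tangent line at $c_1$, truncated below. The integral is unchanged and is at least $\gamma'(c_1)^m\nu(c_1)$. Now let $c_1\to c$.

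By (3.1) and Theorem 2.4, the density exists and equals $\nu/|G|$.

*Step 2: positivity.* Let $s_Z$ be the canonical section of $\mathcal O(Z)$, and put $p_0=\log|s_Z|^2$ for a smooth metric. Write $dd^cp_0=[Z]+\theta$, so that $\theta$ represents $c_1(\mathcal O(-Z))$. By Proposition 2.3(a) and $A>n$, the function $\varphi=p-p_0$ satisfies

$$
|\varphi|\lesssim\log|p_0|,\qquad \varphi\to-\infty\ \text{ along }Z. \tag{3.2}
$$

Let $F=\sum|f_i|^2$, where the $f_i$ generate the maximal ideal of the germ $S'$. By the Nullstellensatz, $p-\epsilon\log F\to-\infty$ along $Z$ for some $\epsilon>0$. For large $M$, the function $\max(p,\epsilon\log F-M)$ equals $p$ near $\{p=c\}$, and equals $\epsilon\log F-M$ near $Z$. Truncate it below and apply Stokes' theorem. We find that $\nu(c)$ is at least $\epsilon^m$ times the Lelong number of the analytic germ $S'$. Thus $\nu>0$.

*Step 3: the value of $\nu$.* Choose a smooth $\zeta:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. Put $\zeta_j=\zeta(p_0/j)$ and

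$$
\mu_j(q)=\int q\;dd^c\zeta_j\wedge(dd^cq)^{m-1}.
$$

For $c'$ sufficiently negative, depending on $j$, we have $\mu_j(p)=\int\zeta_j(dd^c\max(p,c'))^m$. The supports of the $\zeta_j$ shrink to $Z$, so $\mu_j(p)\to\nu$. Also,

$$
\mu_j(p_0)=\int\zeta_j([Z]+\theta)\wedge\theta^{m-1}\longrightarrow Z\cdot(-Z)^{m-1}.
$$

The form $dd^c\zeta_j$ is closed and has compact support disjoint from $Z$. Integration by parts therefore gives

$$
\mu_j(p)-\mu_j(p_0)=\sum_{l=0}^{m-1}\int\varphi\;dd^c\zeta_j\wedge(dd^cp)^l\wedge\theta^{m-1-l}. \tag{3.3}
$$

Fix a Kähler form $\beta$ with $-\beta\le\theta\le\beta$, and a small neighborhood $U$ of $Z$. Choose a smooth convex function $\chi$ that is constant on $(-\infty,-3]$, equals the identity on $[-\frac12,\infty)$, and has $\chi''>0$ on $[-2,-1]$. Put $\chi_j=j\chi(p_0/j)$. Direct differentiation gives

$$
\pm dd^c\zeta_j\le\frac Cj\,(2\beta+dd^c\chi_j).
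$$

The function $\varphi_M=\max(\varphi,-M)$ is bounded and satisfies $\beta+dd^c\varphi_M\ge0$. For $M$ large, depending on $j$, this current dominates $dd^cp$ near the support of $d\zeta_j$. By (3.2), the $l$-th term of (3.3) is at most

$$
\frac{C\log j}{j}\int_U(2\beta+dd^c\chi_j)\wedge(\beta+dd^c\varphi_M)^l\wedge\beta^{m-1-l}
$$

in absolute value. Near $\partial U$ we have $\chi_j=p_0$ and $\varphi_M=\varphi$. So the last integral is independent of large $j$ and $M$, and (3.3) tends to zero. ∎

## 4. The Tangent Cone

### 4.1. A monomial form for Hodge norms

The weight filtrations are defined only near the boundary strata. The next lemma replaces them by globally defined ideals, which can be principalized. For a coherent ideal $\mathcal I$, let $|\mathcal I|$ be the maximum of the absolute values of a set of local generators.

**Lemma 4.1.** *Let $\sigma\not\equiv0$ be a holomorphic section of the Deligne extension of a polarized variation on $Y\setminus E$ with unipotent local monodromies, possibly tensored with a line bundle. There is a canonical finite collection of nonzero coherent ideals on $Y$ with the following property. In any chart and sector, write $\sigma=t^Nb$. For each $\ell$, some member $\mathcal I_\ell$ of the collection contains the coefficients of $b_\ell$, and*

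$$
\|\sigma\|^2\asymp\sum_\ell\tau^\ell|\mathcal I_\ell|^2.
$$

*Proof.* Fix $n'$ such that all weights lie in $[-n',n']$. Consider distinct indices $\mathbf j=(j_1,\dots,j_q)$ and integers $\ell=(\ell_1,\dots,\ell_q)$ in this range. Near $E_{\mathbf j}=\bigcap_pE_{j_p}$, let $\mathcal J_{\mathbf j,\ell}$ be the ideal of coefficients of $\sigma$ modulo the flat subbundle

$$
\sum_{p\le q}W_{\ell_p-1}(N_{j_1}+\dots+N_{j_p}).
$$

For $q=0$, let $\mathcal I_\emptyset=\mathcal J_\emptyset$ be the ideal of coefficients of $\sigma$. Let a prime denote deletion of the last entry, and define inductively

$$
\mathcal I_{\mathbf j,\ell}=\mathcal J_{\mathbf j,\ell}+\mathcal I_{E_{\mathbf j}}\,\mathcal I_{\mathbf j',\ell'}. \tag{4.1}
$$

Since $\mathcal J_{\mathbf j,\ell}\subset\mathcal J_{\mathbf j',\ell'}\subset\mathcal I_{\mathbf j',\ell'}$, the right side equals $\mathcal I_{\mathbf j',\ell'}$ away from $E_{\mathbf j}$. So it extends to a coherent ideal on all of $Y$.

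In a given sector take $\mathbf j=(1,\dots,k)$, and drop it from the notation. The ideal $\mathcal J_\ell$ is generated by the coefficients of the $b_{\tilde\ell}$ with $\tilde\ell\ge\ell$ componentwise. By Theorem 1.1,

$$
\tau^\ell|\mathcal J_\ell|^2\lesssim\|\sigma\|^2.
$$

Put $\ell^{(q)}=(\ell_1,\dots,\ell_q,-n',\dots,-n')$. Expanding (4.1) gives, for some $c>0$,

$$
|\mathcal I_\ell|\lesssim|\mathcal J_\ell|+\sum_{q<k}e^{-cy_{q+1}}|\mathcal J_{\ell^{(q)}}|.
$$

Since $\tau^\ell\lesssim y_{q+1}^{2n'}\tau^{\ell^{(q)}}$, we obtain $\tau^\ell|\mathcal I_\ell|^2\lesssim\|\sigma\|^2$. The reverse inequality for the sum holds because $\mathcal I_\ell$ contains the coefficients of $b_\ell$. ∎

Apply the lemma to $\eta$ and to the section $\bigwedge^m\nabla\eta$ of $\bigwedge^m\mathcal V\otimes K_Y(E)$. The latter is not identically zero, by Theorem 3.1. Principalize all the resulting ideals $G$-equivariantly and add their zero sets to the boundary, shrinking $S^\circ$. We keep the names $Y,E,Z$ for the new model. Proposition 2.3 applies to it as well.

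In a chart on the new model, put

$$
g_P=\sum_{j\le k}\frac{|d\log t_j|^2}{y_j^2}+\sum_{j>k}|dt_j|^2.
$$

Let $\Psi$ be the density of $\omega^m$ with respect to Lebesgue measure in $\log t_1,\dots,\log t_k,t_{k+1},\dots,t_m$.

**Proposition 4.2.** *Every point of $Z$ has a chart with the following properties.*

**(a)** *If two points satisfy $|y-y'|\le M$, their values of $D$ are comparable, and so are their values of $\Psi$. The constants depend only on $M$ and the chart.*

**(b)** *The chart is covered by finitely many regions, on each of which*

$$
g\lesssim\sum_\alpha P_\alpha\,|d\log t^{\kappa_\alpha}|^2+D\,g_P,\qquad
P_\alpha=c_\alpha(y)|t^{\kappa_\alpha}|^2\lesssim D.
$$

*The sum is finite and $\kappa_\alpha\in\mathbb Z_{\ge0}^k$. Each $c_\alpha$ is a product of integer powers of nonzero linear forms with nonnegative coefficients. In particular $\Psi\lesssim D^m$.*

*Proof.* Each old boundary coordinate $\tilde t_j$ is a unit times a nonconstant monomial. So $\tilde y_j=\Lambda_j(y)+O(1)$ for a linear form $\Lambda_j$ of the stated kind. Divide the chart according to the ordering of the $\Lambda_j(y)$. Each region, together with the points at bounded $y$-distance from it, maps into a sector of the old chart.

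By Proposition 2.3, $D\asymp\|\eta\|^2$, and the volume form is comparable to $\|\bigwedge^m\nabla\eta\|^2$. The logarithmic Jacobian of the modification is a unit times a monomial. Lemma 4.1 thus shows that $D$ and $\Psi$ are each comparable to a finite sum of functions of the form $c(y)|t^\kappa|^2$. This proves (a).

For (b), write $\eta=\tilde t^Nb$. If $\mathcal I_\ell$ pulls back to $(t^{\kappa_\ell})$, then $b_\ell$ is divisible by $t^{\kappa_\ell}$. Hence

$$
|db_\ell|\lesssim|t^{\kappa_\ell}|\big(|d\log t^{\kappa_\ell}|+|dt|\big).
$$

The remaining terms of $\nabla\eta$ satisfy

$$
\|N_j\eta\|^2|d\log\tilde t_j|^2\lesssim D\,\tilde y_j^{-2}|d\log\tilde t_j|^2\lesssim D\,g_P.
$$

Now apply Theorem 1.1 and Proposition 2.3(b), with $P_\ell\asymp\tau^\ell|t^{\kappa_\ell}|^2$. ∎

### 4.2. Concentration of the volume

*Definable* will mean definable in the o-minimal structure $\mathbb R_{\rm an,exp}$ [DM]. In a chart, $K$ is a polynomial in the $\log t_j$ and their conjugates, with real analytic coefficients. So $D$ and $\Psi$ are definable. We use that a definable function of $\rho>0$ has a limit in $[-\infty,\infty]$ as $\rho\to0$.

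Take a connected component of an open stratum $\bigcap_{i\in I}E_i\setminus\bigcup_{j\notin I}E_j$ contained in $Z$. Over it, let $T$ be the fiber product of the normal bundles of the $E_i$, $i\in I$, with their zero sections removed. Since $Z$ is projective, $T$ is a smooth quasi-projective $m$-fold with an action of $(\mathbb C^*)^I$.

Choose a smooth retraction of a neighborhood onto the stratum. Identify each $\mathcal O(E_i)$ smoothly with the pullback of its restriction to the stratum. The retraction and the canonical sections of the $\mathcal O(E_i)$ then give a diffeomorphism onto a neighborhood of the zero section of the normal bundle. Call its inverse $\psi$. Using invariant metrics and connections, we make these choices compatibly with $G$.

A *scale* is a pair $(T,\lambda)$, where $\lambda(\rho)\in\mathbb R_{>0}^I$ is definable and tends to $0$ with $\rho$. Put

$$
\psi_\rho(x)=\psi(\lambda(\rho)x).
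$$

On any compact subset of $T$, this is an embedding into $Y\setminus E$ for small $\rho$. A chart trivializes $T$ and also gives the holomorphic map $\iota_\rho(t_I,t')=(\lambda(\rho)t_I,t')$. In these coordinates $\psi$ multiplies each $t_i$, $i\in I$, by a smooth function equal to $1$ on the stratum, and it fixes the stratum. Therefore

$$
\iota_\rho^{-1}\psi_\rho\to{\rm id}\quad\text{in }C^\infty_{\rm loc}, \tag{4.2}
$$

however different the sizes of the $\lambda_i$ are.

Call a scale *essential* if $D\circ\iota_\rho\asymp\rho^2$ and $\Psi\circ\iota_\rho\asymp\rho^{2m}$ locally uniformly on $T$. At any fixed point both ratios have limits, by definability. By Proposition 4.2 and the connectedness of $T$, a scale that is not essential satisfies, locally uniformly,

$$
\rho^{-2}D\circ\iota_\rho\to\infty\quad\text{or}\quad\rho^{-2m}\Psi\circ\iota_\rho\to0. \tag{4.3}
$$

Two scales are *equivalent* if they have the same $T$ and $\lambda_i\asymp\lambda_i'$ for all $i$. For inequivalent scales, the images of fixed compact sets are eventually disjoint. Indeed, either they approach different strata, or some $\lambda_i/\lambda'_i$ tends to $0$ or $\infty$.

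**Proposition 4.3.** *There are finitely many equivalence classes of essential scales. Choose representatives, and let $\mathcal C'$ be the disjoint union of their varieties $T$. For all $R,\varepsilon>0$, there is a compact $U\subset\mathcal C'$ such that, for small $\rho$,*

$$
\operatorname{Vol}\big(\{D<R^2\rho^2\}\setminus\psi_\rho(U)\big)\le\varepsilon\rho^{2m}.
$$

*Proof.* Work in one region of Proposition 4.2(b). The Cauchy–Binet formula gives

$$
\Psi\lesssim\sum_{(A,J)}D^{m-|A|}\prod_{\alpha\in A}P_\alpha\prod_{j\in J}y_j^{-2}. \tag{4.4}
$$

The sum is over the pairs for which the $\kappa_\alpha$, $\alpha\in A$, and the coordinate vectors $e_j$, $j\in J$, together form a basis of $\mathbb R^k$. Fix such a pair and set

$$
\Phi(y)=\Big(\big(\kappa_\alpha\cdot y-\tfrac12\log c_\alpha(y)\big)_{\alpha\in A},\ (y_j)_{j\in J}\Big).
$$

We have $|\partial\log c_\alpha/\partial y_j|\lesssim1/y_j$. Shrink the chart so that every $y_j\ge y_0$ with $y_0$ large. Extend $c_\alpha$ to $\mathbb R^k$ by replacing $y_j$ with $\max(y_j,y_0)$. Then $\Phi$ is a small Lipschitz perturbation of a linear isomorphism. It is thus a definable bi-Lipschitz bijection of $\mathbb R^k$. Define

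$$
y(\rho)=\Phi^{-1}\big((-\log\rho)_{\alpha\in A},\ (0)_{j\in J}\big).
$$

Put $q_\alpha=-\frac12\log(P_\alpha/\rho^2)$, so that $\Phi(y)-\Phi(y(\rho))=(q_A,y_J)$. On $\{D<R^2\rho^2\}$ we have $q_\alpha\ge-C_R$. In the coordinates $(q_A,y_J)$, the chosen term of (4.4) is at most

$$
C_R\,\rho^{2m}\prod_{\alpha\in A}e^{-2q_\alpha}\prod_{j\in J}y_j^{-2}.
$$

The product is integrable on $\{q_\alpha\ge-C_R,\ y_j\ge y_0\}$ and does not depend on $\rho$. All other coordinates range over a bounded set. So the integral of this term over $\{|y-y(\rho)|>M\}$ is an arbitrarily small multiple of $\rho^{2m}$ when $M$ is large, uniformly in $\rho$.

It remains to consider the set $\{|y-y(\rho)|\le M\}$. It is eventually empty if some $y_j(\rho)\to-\infty$. Otherwise, let $I$ be the set of $j$ with $y_j(\rho)\to+\infty$. The other $y_j(\rho)$ are bounded.

If $a_i=0$ for all $i\in I$, then $D\gtrsim1$ on this set, and we may discard it. If not, $\lambda_i=e^{-y_i(\rho)}$ defines a scale, and the set lies in the $\psi_\rho$-image of a fixed compact subset of $T$. By (4.3), we may discard it unless the scale is essential.

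Finitely many charts, regions and pairs $(A,J)$ occur, and the resulting scales do not depend on $R$ or $\varepsilon$. This proves the volume estimate for a finite list of essential scales. Any essential scale carries volume $\gtrsim\rho^{2m}$ inside some $\{D<R^2\rho^2\}$. By the disjointness noted above, it is equivalent to one in the list. ∎

### 4.3. Convergence to the cone

**Theorem 4.4.** *The conclusions of Theorem 0.3 hold at every isolated finite point, with $h^{2,1}_{\rm prim}$ read as the rank of $H^{2,1}$.*

*Proof. Step 1: the limit metric.* Fix an essential scale and a small coordinate ball $U\subset T$. Pull back $\mathbb V$ by $\iota_\rho$. Choose a real flat trivialization that identifies the polarized Hodge structure at the center of $U$ with a fixed reference structure.

Period maps are distance decreasing [G], so the resulting period maps on $U$ form a normal family. In particular, their Hodge norms are locally uniformly equivalent to the reference norm. The holomorphic maps

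$$
\eta_\rho=\rho^{-1}\iota_\rho^*\eta:U\to V
$$

are therefore locally bounded. Along a subsequence, the period maps converge and $\eta_\rho\to\eta_\infty$. Then

$$
\rho^{-2}D\circ\iota_\rho=-\rho^{-2}\log\big(1+\rho^2h(\eta_\rho,\eta_\rho)\big)\longrightarrow r^2:=-h(\eta_\infty,\eta_\infty)
$$

in $C^\infty_{\rm loc}$. By definability, the left side has a pointwise limit as $\rho\to0$. So it converges smoothly without passing to a subsequence.

By (4.2), $r$ is a well-defined function on $T$. The pulled back complex structures converge, and

$$
\rho^{-2}\psi_\rho^*\omega\to\tfrac{\sqrt{-1}}2\,\partial\bar\partial r^2.
$$

Since the scale is essential, $r>0$ and the limit is a Kähler form. Call its metric $g_T$. Theorem 2.4 gives $\rho^{-1}d\circ\psi_\rho\to r$.

*Step 2: the cone structure.* Among the $i\in I$ with $a_i>0$, choose one for which $\lambda_i(\rho)$ is eventually smallest. Let $\xi$ be $a_i^{-1}$ times the generator of the $i$-th factor of $(\mathbb C^*)^I$. The map $\iota_\rho$ sends $\xi$ to $\xi_i$, so Proposition 2.3(c) becomes the exact equation

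$$
\xi\eta_\infty=\eta_\infty. \tag{4.5}
$$

Thus $\xi r^2=r^2$, and this $\mathbb C^*$-action satisfies $r(\lambda x)=|\lambda|^{a_i}r(x)$. The complete real vector field $X=\xi+\bar\xi$ is the gradient of $r^2/2$ and satisfies $\mathcal L_Xg_T=2g_T$. Hence $g_T=dr^2+r^2g_{\rm link}$. Together with Proposition 4.3, this proves (1) and (2) for $S'$, with cone $\mathcal C'$.

*Step 3: descent.* The group $G$ permutes the classes of essential scales. Average $\log\lambda$ over the stabilizer of a class, and transport the result along its orbit. This gives representatives that are permuted by $G$.

Then $G$ acts algebraically on $\mathcal C'$, and the embeddings $\psi_\rho$ are equivariant. The action is free because it is free on $Y\setminus E$. It preserves $r$ and the metric, so it commutes with the $\mathbb C^*$-action. The quotient $\mathcal C=\mathcal C'/G$ satisfies (1) and (2) for $S$.

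*Step 4: threefolds.* Let $n=3$ and $m=\operatorname{rank}H^{2,1}$. In Step 1, $v$ is flat and $\|\Omega-v\|\to0$. So $H^{3,0}$ is constant for the limiting period map. Consequently $V'=H^{2,1}\oplus H^{1,2}$ is a constant symplectic subspace of dimension $2m$, defined over $\mathbb R$.

The differential $d\eta_\infty$ takes values in $F^2$ and is orthogonal to $H^{3,0}$. So it takes values in $H^{2,1}$. It is injective, since $g_T=-h(d\eta_\infty,d\eta_\infty)$. By (4.5), $\eta_\infty$ is a holomorphic Lagrangian immersion into $V'$ carrying $\xi$ to the Euler field.

This is the extrinsic description of a conical affine special Kähler structure [ACD]. Its flat connection is pulled back by $\operatorname{Re}\eta_\infty$. Finally, cover $\mathcal C$ by countably many such balls. On overlaps, the chosen flat trivializations differ by bounded real symplectic matrices. Along one diagonal subsequence all these matrices and all the local data converge, so the flat connections patch. ∎

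### 4.4. Examples and further remarks

**Example 4.5** (a node). Let $n=3$ and $m=1$, with smooth total space. Suppose the only singularity of $X_s$ is a node whose vanishing cycle is nonzero in rational homology. Then $N^2=0$, and the period over the vanishing cycle has a simple zero. Hence

$$
D=\kappa|t|^2(y+c)+O(|t|^3y)
$$

with $\kappa>0$, and $g=\big(\kappa(y+c-1)+O(|t|y)\big)|dt|^2$. Up to a factor $1+O(|t|)$,

$$
d=\sqrt\kappa\,|t|\int_0^\infty e^{-x}\sqrt{y+c-1+x}\,dx=\sqrt D\Big(1-\frac1{8y^2}+O(y^{-3})\Big).
$$

So the error term in Theorem 0.1 cannot be improved. The cone is the punctured flat plane and $\Theta=1$. It is seen at $|t|\asymp\rho|\log\rho|^{-1/2}$, so scales that are pure powers of $\rho$ would not suffice.

**Example 4.6** (a cusp). Suppose instead that the family is $x_1^3+x_2^2+x_3^2+x_4^2=t$ near its only singular point. The vanishing periods have leading order $t^{5/6}$, and the invariant part of $\eta$ is $O(t)$. Thus $D\asymp|t|^{5/3}$ and $\Theta=5/6$. The function $t$ has scaling dimension $6/5$, the value found by Argyres and Douglas [AD].

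**Remark 4.7.** By Theorem 0.3(1) and (2), every pointed measured Gromov–Hausdorff limit of the rescalings at $s$ contains $\mathcal C$, locally isometrically, as an open subset of full measure. We have not shown that such a limit is the metric completion of $\mathcal C$. That would require control of paths through the sets of small volume left out in Proposition 4.3.
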